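\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}

\begin{document}

\title{Radius estimates and uniqueness of CMC hypersurfaces in asymptotically flat manifolds without stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed embedded hypersurfaces of constant mean curvature $H$ in asymptotically flat manifolds of dimension $n\ge3$ and decay rate $q>\frac{n-2}{2}$. Nothing is assumed about their stability, topology, area or diameter, and the metric needs no asymptotic symmetry. When the mass is not zero, we prove that such a hypersurface enclosing a large compact set has inner radius close to $(n-1)/H$. It is either a leaf of the canonical foliation or a cluster of almost round spheres, one of which is centered. Consequently the end has only one foliation by closed CMC hypersurfaces. Under a condition on the scalar curvature which holds for a dense set of metrics, every closed embedded CMC hypersurface near infinity is a leaf. Finally, in a spin manifold of nonnegative scalar curvature, large CMC hypersurfaces can keep meeting a fixed compact set if and only if the manifold contains a Euclidean half-space.
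\end{abstract}

\section{Introduction}

Asymptotically flat (AF) manifolds describe isolated systems in general relativity. Huisken and Yau \cite{HY} foliated the end of an asymptotically Schwarzschild 3-manifold of positive mass by constant mean curvature (CMC) spheres, and defined a center of mass from the leaves; see also Ye \cite{Ye}. Huang \cite{Huang} and Nerz \cite{Nerz} extended the construction to general asymptotics, and Eichmair and Koerber \cite{EK} to all dimensions. The foliation is canonical only to the extent that it is unique, so one would like to know all the large CMC hypersurfaces.

The known results put conditions on the hypersurface. Ye \cite{Ye} considered foliations which are weakly balanced and regular. The theorems of \cite{HY,Huang,Nerz} assume a relation between the inner radius $r_0$ and the size of the surface. For stable spheres enclosing a large compact set, Qing and Tian \cite{QT} dispensed with this relation in asymptotically Schwarzschild 3-manifolds. Ma \cite{Ma} did so in all AF 3-manifolds with decay rate $1$ and nonzero mass, by proving that the ratio of the inner and outer radius tends to $1$. Eichmair and Koerber \cite{EK} reached every decay rate $q>\frac12$ when the scalar curvature is nonnegative, and Chodosh and Eichmair \cite{CE} classified all large stable CMC surfaces in scalar-flat asymptotically Schwarzschild 3-manifolds.

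Stability, or an integral bound replacing it, is used in these works to show that the surface is close to one round sphere. Brendle \cite{Brendle} needs no such condition, but his metrics are exact warped products. Whether stability is needed in general is raised in the remark after Theorem 1.1 of \cite{Ma}. According to \cite{Ma2}, Tian asked whether it can be removed, and when. In \cite{Ma2} Ma found an asymptotically Schwarzschild 3-manifold containing arbitrarily large embedded CMC spheres which enclose the compact part and look like three touching round spheres. We show that clusters of this kind are the only exceptions, and that the radius estimate survives for them.

\begin{Def}
Let $n\ge3$, $q>\frac{n-2}2$ and $\tau>0$. A complete connected smooth Riemannian manifold $(M^n,g)$ is $C^3_{q,\tau}$-AF if the complement of a compact set $K'$ is diffeomorphic to $\R^n\setminus \bar B_1(0)$ and, in these coordinates,
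\[
g_{ij}=\delta_{ij}+h_{ij},\qquad h_{ij}=O_3(r^{-q}),\qquad R=O_1(r^{-n-\tau}).
\]
Here $r=|x|$, $R$ is the scalar curvature, and $u=O_k(r^{-a})$ stands for $\partial^lu=O(r^{-a-l})$, $0\le l\le k$.
\end{Def}

With $\omega=|S^{n-1}|$, the mass is \cite{Bartnik}
\[
m=\lim_{\rho\to\infty}\frac1{2(n-1)\omega}\int_{|x|=\rho}(h_{ij,j}-h_{jj,i})\frac{x^i}{\rho}.
\]
We extend $r$ from $\{|x|\ge2\}$ smoothly to $M$, with values in $[1,2]$ elsewhere.

\begin{Def}
A CMC boundary is a connected hypersurface $\Sigma=\partial\Omega$, where $\Omega\subset M$ is a bounded smooth domain, whose mean curvature $H=\dv_\Sigma\nu$ for the outer unit normal $\nu$ is constant. It encloses $K$ if $K\subset\Omega$. We write
\[
r_0=\min_\Sigma r,\qquad r_1=\max_\Sigma r,\qquad \lambda=\frac{n-1}{H}.
\]
\end{Def}

Every closed connected embedded CMC hypersurface in the end is a CMC boundary. If $r_1$ is large, comparison with the sphere $\{r=r_1\}$ gives $H>0$. We use the following result.

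\paragraph{Eichmair and Koerber's theorem.}
Let $(M,g)$ be $C^3_{q,\tau}$-AF with $m\neq0$. Then the complement of a compact set is foliated by CMC spheres, one for each small $H>0$. Moreover there is $\delta>0$ such that every CMC hypersurface of the form $\{\rho(1+u(y))y:|y|=1\}$ with $\rho>1/\delta$ and $\|u\|_{C^2}<\delta$ is one of these spheres. $\square$

\medskip
Both parts are contained in \cite[Section 2]{EK}, for every $n\geq3$. For the second, the uniqueness in their Lyapunov--Schmidt reduction shows that such a graph corresponds to a critical point of the reduced area function near the origin, and they prove that this function has definite Hessian. We call these spheres the \emph{canonical leaves}.

Our main theorem is the following.

\begin{thm}\label{main}
Let $(M,g)$ be $C^3_{q,\tau}$-AF with $m\ne0$. For every $\delta>0$ there is a compact set $\tilde K$ such that every CMC boundary $\Sigma$ enclosing $\tilde K$ has the following properties.
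\begin{enumerate}
\item $|r_0/\lambda-1|<\delta$.
\item There are points $p_1=0,p_2,\dots,p_N\in\R^n$, with mutual distances greater than $(2-\delta)\lambda$, such that $\Sigma$ has Hausdorff distance less than $\delta\lambda$ from $\bigcup_k\partial B_\lambda(p_k)$, and
\[
1-\delta<\frac{|\Sigma|}{N\omega\lambda^{n-1}}<1+\delta .
\]
\item If $N=1$, then $\Sigma$ is a canonical leaf. If $N\ge2$, then $r_1>(3-\delta)r_0$.
\end{enumerate}
\end{thm}

\begin{rmk}
The examples of \cite{Ma2} have $N=3$, so the second alternative does occur. No bound on $N$ is assumed. The decay of $\nabla R$, which is not required in \cite{Ma}, serves only to treat unbounded $r_1/\lambda$. Theorem \ref{main} holds without it in any class where $r_1/\lambda$ is bounded, such as the stable spheres of \cite{Ma}.
\end{rmk}

Although single CMC hypersurfaces are not unique, the foliation is, with no condition on its leaves.

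\begin{cor}\label{foliation}
Let $(M,g)$ be $C^3_{q,\tau}$-AF with $m\ne0$. Let $S$ be a closed connected manifold, $\hat K\subset M$ compact, and $F:(0,\infty)\times S\to M\setminus\hat K$ a homeomorphism. Suppose that the sets $\Sigma_s=F(\{s\}\times S)$ are smooth CMC hypersurfaces which tend to infinity as $s\to\infty$. Then $\Sigma_s$ is a canonical leaf for all large $s$.
\end{cor}

Recall that $\Sigma$ is stable if $\int_\Sigma(|A|^2+Ric(\nu,\nu))u^2\le\int_\Sigma|\nabla u|^2$ whenever $\int_\Sigma u=0$, where $A$ is the second fundamental form. It is outer-minimizing if no bounded set containing $\Omega$ has smaller perimeter.

\begin{cor}\label{criteria}
Let $(M,g)$ be $C^3_{q,\tau}$-AF with $m\ne0$, and let $\delta>0$. A CMC boundary enclosing a sufficiently large compact set is a canonical leaf as soon as it satisfies one of the following: $r_1\le(3-\delta)r_0$; $|\Sigma|\le(2-\delta)\omega\lambda^{n-1}$; it is star-shaped about the origin; it is outer-minimizing; it is stable.
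\end{cor}

Next we give a class of metrics in which Alexandrov's theorem holds near infinity without exception.

\begin{thm}\label{alexandrov}
Let $(M,g)$ be $C^3_{q,\tau}$-AF with $m\neq0$ and $\tau<\min\{1,2q+2-n\}$. Suppose that near infinity, for some $c>0$,
\begin{equation}\label{Rcond}
R\ge cr^{-n-\tau},\qquad \partial_r(r^nR)\le0 .
\end{equation}
Then every closed connected embedded CMC hypersurface lying outside a certain compact set is a canonical leaf.
\end{thm}

\begin{rmk}
These metrics are dense. Let $g$ be any $C^3_{q,\tau}$-AF metric with $m\ne0$, let $0<\tau'<\min\{\tau,1,2q+2-n\}$, and let $v$ be the decaying solution of $-\Delta v=r^{-n-\tau'}$. For all small $\delta>0$ the metric $(1+\delta v)^{4/(n-2)}g$ satisfies the hypotheses with $\tau'$ in place of $\tau$.
\end{rmk}

It remains to understand large CMC boundaries which pass through the compact part. In dimension three, stable ones were excluded by Eichmair and Metzger \cite{EM} when $R>0$. Carlotto, Chodosh and Eichmair \cite{CCE} excluded them when $R\ge0$ and there is no properly embedded totally geodesic flat plane along which $R$ vanishes. For isoperimetric boundaries with $n\le7$ and $q>n-3$ see \cite{EK2}. On the other hand, Carlotto and Schoen \cite{CS} constructed AF manifolds with $R\ge0$ and $m>0$ which contain a Euclidean half-space, and hence arbitrarily large round spheres through a fixed point. We show that this is the only obstruction. To allow a horizon we use the following notion.

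\begin{Def}
An exterior region is a connected set $M\setminus\cB$ which is spin and has $R\ge0$, where $\cB$ is a bounded open set, possibly empty, with smooth minimal boundary. No condition is imposed in $\cB$.
\end{Def}

\begin{thm}\label{halfspace}
Let $(M,g)$ be $C^3_{q,\tau}$-AF and not flat, with an exterior region $M\setminus\cB$. Let $\Sigma_j=\partial\Omega_j$ be CMC boundaries disjoint from $\bar\cB$, with $H_j\to0$, $r_1(\Sigma_j)\to\infty$ and $r_0(\Sigma_j)$ bounded. Then a subsequence of $\Omega_j$ converges locally smoothly to the union of one or two disjoint open subsets of $M\setminus\bar\cB$, each isometric to a Euclidean half-space. In particular, such a sequence exists if and only if $M\setminus\bar\cB$ contains a Euclidean half-space.
\end{thm}

The spin condition is automatic for orientable 3-manifolds. We do not know how to remove it in higher dimensions.

\begin{cor}\label{global}
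Let $M$ and $\cB$ be as in Theorem \ref{halfspace}. Let $p$ be a point of $\cB$, or a point where the curvature tensor is not zero. Then the conclusions of Theorem \ref{main} and Corollary \ref{criteria} hold for all CMC boundaries disjoint from $\bar\cB$ which enclose $p$ and have $H$ and $1/r_1$ sufficiently small. If the hypotheses of Theorem \ref{alexandrov} also hold, then every CMC boundary disjoint from $\bar\cB$ with $H$ and $1/r_1$ sufficiently small is a canonical leaf.
\end{cor}

We outline the proofs. As in \cite{HY,QT,Ma,EK}, the mass is detected by the first variation along a constant vector field. Those papers control the errors by curvature estimates for $\Sigma$, which fail for clusters. We work instead with the torsion function $V$ of $\Omega$. In Euclidean space this goes back to Reilly \cite{Reilly} and Ros \cite{Ros}. We use Weinberger's function \cite{Weinberger} and the form of Reilly's identity given by Magnanini and Poggesi \cite{MP}. Ciraolo and Maggi \cite{CM} used $V$ to show that almost CMC boundaries of bounded perimeter in $\R^n$ are close to unions of balls.

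The main new estimate, in Sections 2 and 3, is that the trace-free Hessian of $V$ is bounded in $L^2(\Omega)$, although its squared norm scales like $\lambda^{n-2}$. The errors in the mass integral pair this tensor with $\partial h$, and $r^{-1-q}$ is square integrable at infinity exactly when $q>\frac{n-2}2$. Lemma \ref{slow} makes the estimate independent of the number of spheres. Section 4 identifies the blow down limits, and Section 5 proves Theorems \ref{main} and \ref{alexandrov}. In Section 6 we combine the estimates with a spinorial form of Reilly's argument to prove Theorem \ref{halfspace}, and then deduce the corollaries.

\section{Integral estimates}

Throughout we consider a sequence of CMC boundaries $\Sigma_j$ with $r_1\to\infty$. We usually drop the index, take $j$ large, and pass to subsequences freely. The positive constants $C,c$ do not depend on $j$. Integrals refer to $g$ unless $dx$ is written. Geodesic balls are denoted by $B(x,s)$ and coordinate balls by $B_s(x)$, with $B_s=B_s(0)$. Put
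\[
\sigma=\frac{n-2}2,\qquad \ep=q-\sigma .
\]
After decreasing $q$ and $\tau$ we may assume $0<\tau<2\ep<1$; in Theorem \ref{alexandrov} only $q$ has to be decreased. Then $2q<n-1$ and $1+q<n-1$. We need three cases:
\begin{itemize}
\item[(I)] $r_0\to\infty$ and $r_0\le2\lambda$;
\item[(II)] $r_0\to\infty$ and $r_0>2\lambda$;
\item[(III)] $r_0$ is bounded and $\lambda\to\infty$.
\end{itemize}
If $r_0\to\infty$ and $\Sigma$ encloses $K'$, comparison with $\{r=r_0\}$ shows that we are in case (I). We call this the \emph{enclosing case}. Case (II) is needed only for Theorem \ref{alexandrov}.

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. In cases (I) and (II) we replace $(M,g)$ by
\[
\big(\R^n,\ \delta_{ij}+(1-\chi(4r/r_0))h_{ij}\big),\qquad r=|x|,
\]
and $\Omega$ by the bounded domain in $\R^n$ with boundary $\Sigma$. Nothing changes on $\{r\ge r_0/2\}$. We keep the notation $M,g,R$, and set $\vr=(r^2+r_0^2)^{1/2}$. In case (III) we keep the manifold and set $\vr=r$.

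In all cases $|Rm|+\vr|\nabla Rm|\le C\vr^{-2-q}$ and $\dist(\cdot,\Sigma)\le C\vr$. For a small fixed $c_0$, the balls $B(x,4c_0\vr(x))$, rescaled to unit size, have uniformly bounded geometry. Since $\frac12\nabla^2\vr^2=g+O(\vr^{-q})$ and $|\nabla\vr|\le1+O(\vr^{-q})$, we can fix a large $\rho_*$ such that on $\{\vr\ge\rho_*\}$, for every tangent hyperplane $T$,
\begin{equation}\label{convex}
\dv_T(\vr^{1-\beta}\nabla\vr)\ge c\vr^{-\beta},\qquad\beta\in\{0,2q,1+q\}.
\end{equation}
Set
\[
\zeta_0=1-\chi(\vr/\rho_*),\quad \zeta=1-\chi(\vr/2\rho_*),\quad M'=\{\vr\ge2\rho_*\},\quad\Sigma'=\Sigma\cap M' .
\]
In cases (I) and (II) we have $\zeta_0=\zeta=1$ and $\Sigma'=\Sigma$. The vector field $X=\zeta x^i\partial_i$ satisfies $\nabla X=\Id+O_1(\vr^{-q})$.

Let $V$ be the solution of
\[
\Delta V=-\frac n\lambda\ \text{ in }\Omega,\qquad V=0\ \text{ on }\Sigma,
\]
extended by zero to $M$. On $\bar\Omega$ define
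\[
E=\nabla^2V+\frac g\lambda,\qquad P=|\nabla V|^2+\frac{2V}\lambda,\qquad t=|\nabla V|\big|_\Sigma,\qquad L=1+\max|\nabla V|.
\]
By Hopf's lemma, $t>0$ and $P>0$. For a Euclidean ball, $E=0$ and $P=t=1$. We have $\tr E=0$ and
\begin{equation}\label{interior}
\dv E=Ric(\nabla V),\quad \nabla P=2E(\nabla V),\quad \tfrac12\Delta P=|E|^2+Ric(\nabla V,\nabla V).
\end{equation}
On $\Sigma$ we have $\nabla V=-t\nu$ and $\Delta V=\nabla^2V(\nu,\nu)-Ht$, so
\begin{equation}\label{boundary}
E(\nu)=H(t-1)\nu-\nabla^\Sigma t,\qquad\partial_\nu P=2Ht(1-t).
\end{equation}
Green's formula gives, for smooth $\phi$,
\begin{equation}\label{green}
\int_\Sigma\phi t=\frac n\lambda\int_\Omega\phi+\int_\Omega V\Delta\phi .
\end{equation}

We begin with a barrier estimate.

\begin{lem}\label{lip}
Let $s\le c_0\vr(x)$, let $\Gamma$ be a closed set, and suppose that $d=\dist(\cdot,\Gamma)$ satisfies $\Delta d\le C_0/s$ weakly in $B(x,s)\cap\{0<d<s\}$. Let $w\ge0$ be bounded and continuous on $B(x,s)$, with $w=0$ on $\Gamma$ and $|\Delta w|\le\Lambda$ off $\Gamma$. Then the Lipschitz constant of $w$ on $B(x,s/16)$ is at most $C(s^{-1}\sup w+\Lambda s)$. In Euclidean space this holds for all $s$, even if $w$ is not known to be continuous at one point $y_0\in\Gamma$.
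\end{lem}

\begin{proof}
Normalize $s=1$ and $\sup w+\Lambda=1$. Let $y\in\Gamma\cap B(x,1/4)$. For a large constant $K$ the function
\[
16\dist(\cdot,y)^2+K\big(1-e^{-(C_0+1)d}\big)
\]
has weak Laplacian at most $-1$ in $B(y,1/4)\setminus\Gamma$, and it is at least $w$ on the boundary of this set. So $w\le C\dist(\cdot,y)$ there. It follows that $w\le Cd$ on $B(x,1/8)$. Now use the interior gradient estimate on balls of radius $\min\{d,1/16\}$. For the last statement, add $\delta|\cdot-y_0|^{2-n}$ to the barrier and let $\delta\to0$.
\end{proof}

Since $H>0$, the Riccati comparison shows that the lemma applies to $w=V$ and $\Gamma=M\setminus\Omega$.

\begin{lem}\label{height}
We have $V\le C\min\{\lambda,L\vr\}$, and $|\nabla V|\le C$ on $\{\vr\ge\lambda\}$. For $\rho\ge1$,
\begin{equation}\label{tmass}
\int_{\Sigma\cap\{\vr\le\rho\}}t\le C\rho^n\lambda^{-1}+C\rho^{n-2}\min\{\lambda,L\rho\}.
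\end{equation}
\end{lem}

\begin{proof}
Clearly $V\le CL\vr$. Suppose $V_*=\max V\ge\lambda$. There is a function $u$ with $\Delta u\ge1$ and $|u|\le C\vr^2$: take $\vr^2$, and in case (III) add a bounded solution of $\Delta v=C\chi(\vr/\rho_*)$. By \eqref{green}, $V+nu/\lambda$ is subharmonic on $M$. The maximum principle on $\{\vr\le10\lambda\}$ gives a point $z$ with $\vr(z)\ge10\lambda$ and $V(z)\ge V_*-C\lambda$.

The ball $\bar B_{2\lambda}(z)$ is not contained in $\Omega$. Otherwise we could translate it away from the origin until it touches $\Sigma$ from inside, and its mean curvature $(\frac12+o(1))H$ would be at least $H$. So $V$ has a zero in this ball. By Lemma \ref{lip}, $V\le V_*/2$ on a ball of radius $c\lambda$ about the zero. The weak Harnack inequality for $V_*-V$ on $B_{6\lambda}(z)$ gives $cV_*\le V_*-V(z)+C\lambda$. Thus $V_*\le C\lambda$.

The gradient bound follows from Lemma \ref{lip}, and \eqref{tmass} follows from \eqref{green} with $\phi=\chi(\vr/\rho)$.
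\end{proof}

For a field of endomorphisms $k$ put
\[
\cS(k)=\int_\Omega\langle E,k\rangle+\int_\Sigma(1-t)\tr_\Sigma k .
\]
Let $G=Ric-\frac R2g$. The next identity replaces the first variation formula.

\begin{lem}\label{identity}
For every smooth vector field $Y$ on $\bar\Omega$,
\[
\cS(\nabla Y)=-\int_\Omega Ric(\nabla V,Y)=\int_\Omega V\langle G,\nabla Y\rangle-\frac12\int_\Omega R\langle\nabla V,Y\rangle .
\]
\end{lem}

\begin{proof}
By \eqref{interior}, $\int_\Omega\langle E,\nabla Y\rangle=\int_\Sigma E(\nu,Y)-\int_\Omega Ric(\nabla V,Y)$. By \eqref{boundary} and the divergence theorem on $\Sigma$,
\[
\int_\Sigma(1-t)\dv_\Sigma Y=\int_\Sigma\big(H(1-t)\langle Y,\nu\rangle+\langle\nabla^\Sigma t,Y\rangle\big)=-\int_\Sigma E(\nu,Y).
\]
This proves the first equality. The second holds because $\dv G=0$ and $V=0$ on $\Sigma$.
\end{proof}

Our aim is to bound the energy
\[
\cE=\int_\Omega|E|^2+H\int_{\Sigma'}(1-t)^2+H\int_{\Sigma\setminus\Sigma'}t .
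\]
The last term occurs only in case (III), where it is at most $C\min\{1,L/\lambda\}$ by \eqref{tmass}.

Let $f=\min\{|P-1|,1\}$. Then $|\nabla f||\nabla V|\le4|E|$ in $\Omega$, and $tf^2\le C\min\{t,(1-t)^2\}$ on $\Sigma$. The identity $\frac n\lambda\int_\Omega f^2=\int_\Sigma tf^2+2\int_\Omega f\langle\nabla f,\nabla V\rangle$ therefore gives
\begin{equation}\label{fL2}
\int_\Omega f^2\le C\lambda^2\cE .
\end{equation}
Put $\cQ'=\int_\Omega\vr^{-2-2q}$. Let $\cQ=\lambda^{-2\ep}$ in cases (I) and (III), and $\cQ=\cQ'$ in case (II). Since $2+2q=n+2\ep$, in all cases
\[
\cQ+\cQ'\le Cr_0^{-2\ep},\qquad\int_{\Omega\cap\{\vr\ge\lambda\}}\vr^{-2-2q}\le C\cQ .
\]

\begin{lem}\label{slow}
Suppose that $k$ vanishes outside $M'$ and $|k|\le C\vr^{-q}$. Suppose also that on $\{\vr\ge\lambda\}$ it is smooth with $|\nabla k|\le C\vr^{-1-q}$. Then
\[
\lambda^{-1}|\cS(k)|\le C\sqrt{\cQ\cE}+C\cQ+o(1)\cE .
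\]
\end{lem}

\begin{proof}
Using $\chi(\vr/\lambda)$ we split $k$ into two parts, which we treat separately.

\emph{Step 1: $k$ is supported in $\{\vr\le2\lambda\}$.} This part is absent in case (II). We have $\lambda^{-1}\|k\|_{L^2}\le C\lambda^{-\ep}$, which bounds the interior term. Since $1\le2t+(1-t)^2$, \eqref{tmass} gives
\[
|\Sigma\cap\{2\lambda\le\vr\le4\lambda\}|\le C\lambda^{n-1}+C\lambda\cE .
\]
Apply $\int_\Sigma\dv_\Sigma Z=H\int_\Omega\dv Z$ to $Z=\zeta_0\chi(\vr/2\lambda)\vr^{1-2q}\nabla\vr$. The right side is at most $C\lambda^{n-1-2q}$. The derivative of $\zeta_0$ contributes a nonnegative term on the left. So by \eqref{convex},
\[
\lambda^{-1}\int_{\Sigma'\cap\{\vr\le2\lambda\}}\vr^{-2q}\le C\lambda^{-2\ep}+C\lambda^{-2q}\cE .
\]
The Cauchy--Schwarz inequality now bounds the boundary term.

\emph{Step 2: $k$ is supported in $\{\vr\ge\lambda\}$.} Here $k$ need not be square integrable, so we first subtract the derivative of a vector field. On the support of $k$ we have $P\le C$ by Lemma \ref{height}, and $\sup|k|=o(1)$. Thus $\Theta=|k||E|+|\nabla k|$ satisfies
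\begin{equation}\label{Theta}
\|\Theta\|_{L^2(\Omega)}\le o(1)\sqrt\cE+C\sqrt\cQ .
\end{equation}
Put
\[
\beta=1-\chi(4P),\qquad Y=\lambda\beta\,k(\nabla V),\qquad \hat k=\nabla Y+\beta k .
\]
Since $\nabla^2V=E-g/\lambda$ and $|\nabla\beta|\le C|E|$, we have $|\hat k|\le C\lambda\Theta$ and $|\nabla(\beta k)|\le C\Theta$. Write $k=(1-\beta)k-\nabla Y+\hat k$. From $1-\beta\le2f$ and \eqref{fL2} we get $|\cS((1-\beta)k)|\le o(1)\lambda\cE$. Lemma \ref{identity} gives $|\cS(\nabla Y)|\le C\lambda\cQ$.

For the last term let $Z=(1-P^{-1/2})\nabla V$, so that $Z=(1-t)\nu$ on $\Sigma$. On the support of $\hat k$ we have $\frac14\le P\le C$, hence $|Z|\le Cf$ and $|\nabla Z|\le C(|E|+f/\lambda)$. The divergence theorem for $(\tr\hat k)Z-\hat k(Z)$ gives
\[
\int_\Sigma(1-t)\tr_\Sigma\hat k=\int_\Omega\Big(\tr\hat k\,\dv Z-\tr(\hat k\circ\nabla Z)+Z^i\big(\nabla_i\hat k^l_l-\nabla_l\hat k^l_i\big)\Big).
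\]
In the last term the second derivatives of $Y$ cancel by the Ricci identity, leaving $-Ric(Z,Y)+O(f\Theta)$. Therefore
\[
|\cS(\hat k)|\le C\int_\Omega\Theta\,(\lambda|E|+f)+C\lambda\cQ .
\]
We conclude with \eqref{fL2} and \eqref{Theta}.
\end{proof}

Let $\xi=\nabla V+X/\lambda$. For a Euclidean ball $\lambda\xi$ is the center, and in general
\begin{equation}\label{dxi}
\nabla\xi=E+O(\lambda^{-1}\vr^{-q}).
\end{equation}
Lemma \ref{identity} with $Y=\nabla V$ is Reilly's formula
\[
\int_\Omega|E|^2+\int_\Omega Ric(\nabla V,\nabla V)=H\int_\Sigma t(1-t).
\]
Since $t(1-t)+(1-t)^2=1-t$ and $H\int_{\Sigma'}(1-t)=\lambda^{-1}\cS(1_{M'}\Id)$, it implies
\[
\cE\le-\int_\Omega Ric(\nabla V,\nabla V)+\lambda^{-1}\cS(1_{M'}\Id)+2H\int_{\Sigma\setminus\Sigma'}t .
\]
Apply Lemma \ref{slow} to $1_{M'}\Id-\nabla X$ and Lemma \ref{identity} to $X$. We obtain the basic inequality
\begin{equation}\label{basic}
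\frac12\cE\le\int_\Omega V\langle G,\nabla\xi\rangle-\frac12\int_\Omega R\langle\nabla V,\xi\rangle+2H\int_{\Sigma\setminus\Sigma'}t+C\cQ .
\end{equation}
By \eqref{dxi} and Lemma \ref{height},
\begin{equation}\label{Gterm}
\Big|\int_\Omega V\langle G,\nabla\xi\rangle\Big|\le CL\sqrt{\cQ'\cE}+C\cQ' .
\end{equation}
Also, for every smooth function $u$,
\begin{equation}\label{Rterm}
\int_\Omega u\langle\nabla V,\xi\rangle=\int_\Omega u|\nabla V|^2-\int_\Omega\frac V\lambda\dv(uX).
\end{equation}

In the enclosing case, cutting off the metric has created scalar curvature inside $\Omega$, and this is where the mass is found. Write
\[
R_{in}=\chi(2r/r_0)R,\qquad R_{out}=R-R_{in},\qquad\bar m=2(n-1)\omega m .
\]
Then $|R_{in}|\le Cr_0^{-2-q}$ and $\int(|R_{out}|+|\dv(R_{out}X)|)\le Cr_0^{-\tau}$. Let $b\in\R^n$ be the Euclidean mean value of $\xi$ over $B_{r_0}$. It is also the mean value of $\nabla V$.

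\begin{lem}\label{inner}
In the enclosing case, let $(Y,\bar Y)$ be $(\xi,b)$, or $(a,a)$ for a constant unit vector $a$. Then
\[
\int_\Omega R_{in}\langle\nabla V,Y\rangle=\bar m\,b\cdot\bar Y+O\big(Lr_0^{-\tau}|\bar Y|+Lr_0^{-\ep}\sqrt\cE+L^2r_0^{-2\ep}\big).
\]
\end{lem}

\begin{proof}
Put $\mathcal Lh=h_{ij,ij}-h_{ii,jj}$. Let $h^0$ be a fixed smooth tensor on $\R^n$ which agrees with the original $h$ for $r\ge2$. Then $|\mathcal Lh^0|\le C(1+r)^{-n-\tau}$ and $\int\mathcal Lh^0dx=\bar m$. The cut off tensor $\tilde h$ satisfies $R=\mathcal L\tilde h+O(\vr^{-2-2q})$. Since $\tilde h-h^0$ is supported in $\bar B_{r_0/2}$, the function $\mathcal L(\tilde h-h^0)$ is orthogonal to the affine functions. Hence
\[
\int R_{in}\,dx=\bar m+O(r_0^{-\tau}),\qquad\int xR_{in}\,dx=O(r_0^{1-\tau}).
\]
On $B_{r_0}$ we have $|\xi|\le CL$, and by \eqref{dxi} $|\partial\xi|\le C|E|+CLr_0^{-1-q}$. The Poincar\'e inequality gives
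\[
\int|R_{in}||\xi-b|\,dx\le Cr_0^{-\ep}\big(\sqrt\cE+Lr_0^{-\ep}\big).
\]
Finally, on $B_{r_0}$,
\[
\langle\nabla V,Y\rangle\sqrt{\det g}=(b-x/\lambda)\cdot\bar Y+O(L|\xi-b|+L^2r_0^{-q}).
\]
Multiply by $R_{in}$ and integrate.
\end{proof}

\begin{lem}\label{energy}
In cases (I) and (III) we have $\cE\le CL^2$.
\end{lem}

\begin{proof}
In the enclosing case, Lemma \ref{inner} and \eqref{Rterm} with $u=R_{out}$ give $|\int_\Omega R\langle\nabla V,\xi\rangle|\le CL^2+CL\sqrt\cE$. Otherwise the same bound follows from \eqref{Rterm} with $u=R$. Insert this and \eqref{Gterm} into \eqref{basic}.
\end{proof}

\begin{rmk}
If $r_1\le C\lambda$, then $|\xi|\le CL$ on $\Omega$ and \eqref{Rterm} is not needed. This is the only use of the assumption on $\nabla R$ in the proof of Theorem \ref{main}.
\end{rmk}

\section{Pointwise estimates}

In this section we are in case (I) or (III).

\begin{lem}\label{flow}
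In $\Omega$ we have $|E|\le CL(L/V)^{n/2}$. Along the forward gradient line of $V$ starting at $x\in\Omega$, the function $P$ varies by at most $CL^2(L/V(x))^\sigma$. In particular,
\begin{equation}\label{Pflow}
P\le\frac2\lambda\max V+CL^2(L/V)^\sigma .
\end{equation}
\end{lem}

\begin{proof}
Let $s=cV(x)/L$. By Lemma \ref{height}, $s\le\min\{c_0\vr(x),\lambda\}$, and $B(x,s)\subset\Omega$. Since $\Delta V$ is constant, $\Delta E=Rm*\nabla^2V+\nabla Rm*\nabla V$. So on this ball $|\Delta E|\le Cs^{-2}|E|+CLs^{-1}\vr^{-2-q}$. The mean value inequality and Lemma \ref{energy} give
\[
|E|(x)\le Cs^{-n/2}\sqrt\cE+CLs\vr^{-2-q}\le CLs^{-n/2}.
\]
Along a gradient line $|dP|\le2|E|\,dV$ by \eqref{interior}, and we integrate. The line stays in a compact subset of $\Omega$, and $\nabla V\to0$ along a sequence of times. This gives \eqref{Pflow}.
\end{proof}

To bound $L$ in case (III) we need a Liouville theorem. In that case we may assume that $\Sigma_j$ converges locally in the Hausdorff sense to a closed set $\Sigma_\infty$. Since $\Sigma_j$ is connected, $\Sigma_\infty$ meets every large coordinate sphere.

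We call a closed set $\Gamma$ \emph{minimal} if, whenever $u\in C^2$ and $u|_\Gamma$ has a local maximum at $y$, there is a hyperplane $T$ with $\tr_T\nabla^2u(y)\le0$. These are White's $(n-1,0)$ sets \cite{White}. By making the maximum strict one sees that $\Sigma_\infty$ is minimal, and that limits of minimal sets under $C^1$ convergence of metrics are minimal.

\begin{lem}\label{liouville}
In case (III), let $w\ge0$ be continuous on $M$, zero on $\Sigma_\infty$, and harmonic off $\Sigma_\infty$. If $w=O(r^{4/5})$, then $w=0$.
\end{lem}

\begin{proof}
Suppose not. Since $w$ is subharmonic, $\mathcal M(\rho)=\max_{r\le\rho}w$ is attained on $\{r=\rho\}$. Let $\rho_k$ maximize $\rho^{-9/10}\mathcal M(\rho)$ on $[k,\infty)$. The Riccati comparison on both sides of $\Sigma_j$ and $H_j\to0$ show that Lemma \ref{lip} applies with $\Gamma=\Sigma_\infty$. So a subsequence of $w(\rho_k\,\cdot)/\mathcal M(\rho_k)$ converges locally uniformly on $\R^n\setminus\{0\}$ to a function $w_\infty$ with
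\[
\max_{|y|=1}w_\infty=1,\qquad 0\le w_\infty\le\max\{1,|y|^{9/10}\}.
\]
Let $\Gamma\subset\R^n$ be the limit of $\Sigma_\infty/\rho_k$, and put $w_\infty(0)=0$. Then $w_\infty$ vanishes on $\Gamma$ and is harmonic off $\Gamma$. The set $\Gamma$ meets every sphere about $0$ and is minimal away from $0$.

It is also minimal at $0$. Otherwise there is $u$ such that $u|_\Gamma$ has a strict local maximum at $0$ and $\tr_T\nabla^2u>0$ near $0$ for all $T$. For small $\delta>0$, the restriction of $u+\delta\log|y|$ to $\Gamma$ has a local maximum at a nonzero point near $0$. This is impossible, because $\tr_T\nabla^2\log|y|\ge(n-3)|y|^{-2}\ge0$.

Next, $d=\dist(\cdot,\Gamma)$ is superharmonic off $\Gamma$. Indeed, let $\phi$ touch $d$ from below at $x\notin\Gamma$, let $y\in\Gamma$ be a nearest point, and put $e=(x-y)/|x-y|$. As $\phi\le|\cdot-y|$, we have $\nabla\phi(x)=e$ and $\nabla^2\phi(x)(e,e)\le0$. For every $K>0$, the restriction of $\exp(K\phi(\cdot+x-y))$ to $\Gamma$ has a local maximum at $y$. Letting $K\to\infty$ in the definition of minimality gives $\tr_{e^\perp}\nabla^2\phi(x)\le0$. So $\Delta\phi(x)\le0$.

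Lemma \ref{lip} on $B_s$, with $s\to\infty$, now shows that $w_\infty$ is constant. This is a contradiction.
\end{proof}

\begin{thm}\label{bound}
$L\le C$ and $\cE\le C$.
\end{thm}

\begin{proof}
Suppose $L\to\infty$. Let $w_j=V/L$, and let $x_j$ be a maximum point of $|\nabla V|$, so that $|\nabla w_j|(x_j)\to1$. Since $\sigma\ge\frac12$ and $|\nabla w_j|\le1$, \eqref{Pflow} and Lemma \ref{height} give
\[
|\nabla w_j|\le CL^{-1}+C(1+w_j)^{-1/4}.
\]
Thus $w_j(x_j)\le C$. Integrating, $w_j\le C(1+s)^{4/5}$ on $B(x_j,s)$ for each fixed $s$ and all large $j$.

If $\vr(x_j)\to\infty$, Lemma \ref{lip} gives $1\le Cs^{-1/5}$ for every $s\ge1$, which is absurd. Otherwise we are in case (III) and $x_j$ is bounded. Then $w_j\to0$ locally uniformly by Lemma \ref{liouville}, and Lemma \ref{lip} gives $|\nabla w_j|(x_j)\to0$, again a contradiction. The bound on $\cE$ follows from Lemma \ref{energy}.
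\end{proof}

The bound on $\cE$ controls $1-t$ well only where $\vr\ge\lambda$. To reach smaller radii we first prove a one-sided estimate.

\begin{lem}\label{upper}
$P\le1+CV^{-\sigma}$ and $P\le1+C\ell^{-\sigma}$, where $\ell=\min\{\vr,\lambda\}$.
\end{lem}

\begin{proof}
Let $z$ be a maximum point of $V$. If $V(z)\ge\lambda/2$, then $|\nabla P|\le C\lambda^{-n/2}$ on $B(z,c\lambda)\subset\Omega$ by Lemma \ref{flow}, and \eqref{fL2} gives $f(z)\le C\lambda^{-\sigma}$. So in any case $2V(z)/\lambda=P(z)\le1+C\lambda^{-\sigma}$. The first estimate follows from \eqref{Pflow} and $V\le C\lambda$.

Let $x_0$ maximize $\ell^\sigma(P-1)$ on $\bar\Omega$, and assume $p=P(x_0)-1>0$. Take $s=c\ell(x_0)$, with $c\le\min\{c_0,\frac1{3n+4}\}$ so small that $P-1\le2p$ on $\bar B(x_0,s)$. We must show $p\le Cs^{-\sigma}$. Let $K>4$ be a large constant and $\theta=1/(8K)$. By the first estimate we may assume $V(x_0)<\theta s$. Let $y$ be a maximum point of
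\[
u=P-1+p\Big(\frac{KV}s+\frac{KV^2}{s^2}-\frac{2\dist(\cdot,x_0)^2}{s^2}\Big)
\]
on $\bar\Omega\cap\bar B(x_0,s)\cap\{V\le\theta s\}$. Since $u(y)\ge p$, we have $P(y)-1\ge3p/4$ and $y\notin\partial B(x_0,s)$.

If $y\in\Sigma$, then $t(y)>1$, and \eqref{boundary} gives $\partial_\nu u\le p(4-K)/s<0$. This is impossible. If $V(y)=\theta s$, the first estimate gives $p\le Cs^{-\sigma}$. Otherwise $y$ is an interior maximum. There $|\nabla V|^2\ge1-2s/\lambda$, so by \eqref{interior}
\[
0\ge\Delta u\ge-C\vr^{-2-q}+\frac p{s^2}\Big(K\big(2|\nabla V|^2-\tfrac{3ns}\lambda\big)-C\Big)\ge-C\vr^{-2-q}+\frac{p(K-C)}{s^2}.
\]
For $K$ large this gives $p\le Cs^{-q}\le Cs^{-\sigma}$.
\end{proof}

\begin{thm}\label{weighted}
$\displaystyle\int_{\Sigma'}|1-t|\,\vr^{-1-q}\le Cr_0^{-\ep}$.
\end{thm}

\begin{proof}
From $1\le2t+(1-t)^2$, \eqref{tmass} on dyadic annuli, and $\cE\le C$, we get $\int_{\Sigma\cap\{\vr\ge\lambda\}}\vr^{-2-2q}\le C\lambda^{-1-2\ep}$. By Cauchy--Schwarz,
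\[
\int_{\Sigma\cap\{\vr\ge\lambda\}}|1-t|\vr^{-1-q}\le C\lambda^{-\ep}.
\]
On $\Sigma\cap\{\vr\le\lambda\}$, Lemma \ref{upper} gives $(t-1)_+\le Ct\vr^{-\sigma}$. Using \eqref{tmass} on dyadic annuli again, we find
\[
\int_\Sigma(t-1)_+\vr^{-1-q}\le Cr_0^{-\ep}.
\]
Let $Z=\zeta_0\vr^{-q}\nabla\vr$. Then $|\nabla Z|\le C\vr^{-1-q}$, and $\dv_\Sigma Z\ge c\zeta_0\vr^{-1-q}$ by \eqref{convex}. Lemma \ref{identity} gives
\[
\int_\Sigma(1-t)\dv_\Sigma Z\le C\sqrt{\cQ'\cE}+C\cQ'\le Cr_0^{-\ep}.
\]
Since $|1-t|=(1-t)+2(t-1)_+$, the theorem follows.
\end{proof}

\section{Blow down analysis}

In this section we are in case (I), and $r_0/\lambda\to\kappa\in[0,2]$. Choose base points $x_j\in\R^n$. They are arbitrary if $\kappa>0$, and $x_j=0$ if $\kappa=0$. We rescale by $y=(x-x_j)/r_0$, so that the metrics converge to the Euclidean one in $C^3$. Let $\hat\Sigma_j$ and $\hat\Omega_j$ be the rescaled sets, $\mu_j$ the area measure of $\hat\Sigma_j$, and $W_j=V/r_0$. By Lemma \ref{height} and Theorem \ref{bound}, $W_j$ converges locally uniformly to a Lipschitz function $W\ge0$. We write $[S]$ for the area measure of a hypersurface $S$.

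\begin{lem}\label{blowdown}
Along a subsequence the following hold.
\begin{enumerate}
\item $W_j\to W$ in $C^2_{loc}(\{W>0\})$. Each component $U$ of $\{W>0\}$ is the positivity set of a polynomial with Hessian $-\kappa\,\Id$, which equals $W$ on $U$.
\item $\mu_j\to\mu=\sum_Ut_U[\partial U]$ with constants $0<t_U\le1$, and $\hat\Sigma_j\to\operatorname{spt}\mu$ locally in the Hausdorff sense.
\item If $\kappa=0$, there are one or two components, and they are half-spaces.
\item If $\kappa>0$, each $U$ is a ball of radius $1/\kappa$, $t_U=1$, and $\hat\Omega_j\to\{W>0\}$ in $L^1_{loc}$. Away from the points where two balls touch, $\hat\Sigma_j$ converges in $C^2$ with multiplicity one.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{flow}, $r_0|E|\le Cr_0^{-\sigma}W_j^{-n/2}$. This gives the $C^2$ convergence, and $\nabla^2W=-\kappa\,\Id$ on $\{W>0\}$. So $W$ agrees on $U$ with a concave polynomial. The set $U$ is open and closed in the convex set where this polynomial is positive, so the two sets coincide. If $\kappa=0$, then $W$ has a zero on the unit sphere, so the polynomial is not constant. Thus $U$ is a ball or a half-space, and $|\nabla W|$ has a constant boundary value $t_U>0$. By Lemma \ref{upper}, $t_U\le1$.

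By \eqref{green}, the measures $t\mu_j=\Delta W_j+n(r_0/\lambda)1_{\hat\Omega_j}$ are locally bounded. We claim that $|1-t|\mu_j\to0$ on compact sets. If $\kappa=0$, Theorem \ref{weighted} bounds the mass of this measure on a fixed ball by $Cr_0^{1-n}r_0^{1+q-\ep}=Cr_0^{-\sigma}$. If $\kappa>0$, use $\int(1-t)^2d\mu_j\le Cr_0^{2-n}$ and $1\le2t+(1-t)^2$.

So the areas are locally bounded, $\hat\Omega_j$ converges in $L^1_{loc}$ to a set $\hat\Omega$, and $\mu_j$ converges to
\[
\mu=\Delta W+n\kappa1_{\hat\Omega}=\sum_Ut_U[\partial U]+n\kappa\big(1_{\hat\Omega}-1_{\{W>0\}}\big).
\]
The mean curvatures are bounded. By Allard's compactness theorem \cite{Allard}, $\mu$ is the weight of an integral varifold, so the last term vanishes. The monotonicity formula gives the Hausdorff convergence.

If $\kappa=0$, then $\mu\neq0$ because $\hat\Sigma_j$ meets the unit sphere, and there are at most two disjoint half-spaces. If $\kappa>0$, two spheres $\partial U$ share at most one point, so integrality gives $t_U=1$. The radius of $U$ is $t_U/\kappa$. The last statement follows from Allard's regularity theorem and Schauder estimates.
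\end{proof}

\section{Mass integral}

In this section we prove Theorems \ref{main} and \ref{alexandrov}.

\begin{lem}\label{mass}
In the enclosing case, $|m|\,|b|\le C(r_0^{-\ep}+r_0^{-\tau})$.
\end{lem}

\begin{proof}
Apply Lemma \ref{identity} to a constant unit vector $a$. Since $|\nabla a|\le C\vr^{-1-q}$, Theorems \ref{bound} and \ref{weighted} give $|\cS(\nabla a)|\le Cr_0^{-\ep}$. Also $\int V|G||\nabla a|\le C\cQ'\le Cr_0^{-2\ep}$ and $\int|R_{out}|\le Cr_0^{-\tau}$. Hence
\[
\int_\Omega R_{in}\langle\nabla V,a\rangle=O(r_0^{-\ep}+r_0^{-\tau}).
\]
By Lemma \ref{inner}, the left side is $\bar m\,b\cdot a$ up to an error of the same size.
\end{proof}

\paragraph{Proof of Theorem \ref{main}.}
It suffices to prove the conclusions along a subsequence of an arbitrary sequence in the enclosing case. By Lemma \ref{mass}, $b\to0$. Apply Lemma \ref{blowdown} with $x_j=0$. The unit ball $B_1$ lies in every $\hat\Omega_j$. So it is disjoint from $\operatorname{spt}\mu$, while some point $y_0\in\partial B_1$ belongs to $\operatorname{spt}\mu$. Hence $B_1$ either lies in one component $U$ or is disjoint from $\{W>0\}$.

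We exclude the second possibility. For $\kappa>0$ it contradicts $\hat\Omega_j\to\{W>0\}$. For $\kappa=0$ it forces $U=\{y\cdot y_0>1\}$ to be a component, and a second component can only lie on the opposite side of $B_1$. So near $y_0$ we have $\mu=t_U[\partial U]$ with $t_U\le1$. By Allard's theorem $\hat\Sigma_j$ is a single graph near $y_0$. But $\hat\Omega_j$ contains $B_1$ and, eventually, each compact subset of $U$. Thus it lies on both sides of this graph, which is impossible.

So $B_1\subset U$, and $\nabla W(0)=\lim b=0$. Therefore $U$ is not a half-space, and it is a ball centered at the origin. Since $W(y_0)=0$, its radius is $1$. This shows $\kappa=1$ and proves (1).

Now Lemma \ref{blowdown} applies with arbitrary base points. Let $p_1,\dots,p_N$ be the critical points of $V$ in $\{V\ge\lambda/4\}$. In any blow down, the critical points of $W$ in $\{W>0\}$ are the centers of the balls. They are nondegenerate, and $W=\frac12$ there. So the rescaled points $p_k$ converge locally to the centers, exactly one to each. Since the base points are arbitrary, the following hold uniformly in $k$:
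\begin{itemize}
\item the mutual distances of the $p_k$ are at least $(2-o(1))\lambda$;
\item $\Sigma$ has Hausdorff distance $o(\lambda)$ from $\bigcup_k\partial B_\lambda(p_k)$;
\item if each point of $\Sigma$ is assigned to a nearest $p_k$, then each part has area $(1+o(1))\omega\lambda^{n-1}$.
\end{itemize}
Indeed, a failure would contradict Lemma \ref{blowdown} with base points at the place of failure. One of the $p_k$ is $o(\lambda)$, and we replace it by $0$. This proves (2), and shows that $r_1\ge(3-o(1))r_0$ if $N\ge2$. If $N=1$, then $\Sigma/r_0$ converges in $C^2$ to the unit sphere, and $\Sigma$ is a canonical leaf by Eichmair and Koerber's theorem. $\square$

\paragraph{Proof of Theorem \ref{alexandrov}.}
Suppose there is a sequence of CMC boundaries with $r_0\to\infty$, none of which is a canonical leaf. We have $L\le C$, by Theorem \ref{bound} in case (I) and by Lemma \ref{height} in case (II). So \eqref{basic} and \eqref{Gterm} give
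\begin{equation}\label{alex1}
\frac12\cE+\int_\Omega R\langle\nabla V,\xi\rangle\le C(\cQ+\cQ').
\end{equation}
On $\{r\ge r_0\}$, condition \eqref{Rcond} gives
\begin{equation}\label{alex2}
\dv(RX)=r\partial_rR+(n+O(r^{-q}))R\le C\vr^{-2-2q}.
\end{equation}

Consider first the enclosing case. By Theorem \ref{main}, $N\ge2$. Since $\Sigma$ is connected, the blow down about the origin contains $B_1$ and a second ball touching it. By Lemmas \ref{inner} and \ref{mass}, and since $\tau<2\ep$,
\[
\int_\Omega R_{in}\langle\nabla V,\xi\rangle\ge-\frac12\cE-o(r_0^{-\tau}).
\]
On $B_{r_0}$ the field $\xi$ is bounded, and after rescaling it tends to $0$ pointwise. So $\int_{B_{r_0}}R_{out}\langle\nabla V,\xi\rangle=o(r_0^{-\tau})$. On $\Omega\setminus B_{r_0}$ we integrate by parts as in \eqref{Rterm}. The boundary term is $o(r_0^{-\tau})$, because $V=o(\lambda)$ on $\partial B_{r_0}$. By \eqref{alex2},
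\[
\int_{\Omega\setminus B_{r_0}}R\langle\nabla V,\xi\rangle\ge\int_{\Omega\setminus B_{r_0}}R|\nabla V|^2-o(r_0^{-\tau})\ge cr_0^{-\tau},
\]
where the last step uses the second ball. Now \eqref{alex1} gives $cr_0^{-\tau}\le Cr_0^{-2\ep}$, a contradiction.

In the remaining cases $\Omega\subset\{r\ge r_0\}$. Then \eqref{Rterm}, \eqref{alex1} and \eqref{alex2} give
\begin{equation}\label{alex3}
\cE+\int_\Omega R|\nabla V|^2\le C(\cQ+\cQ').
\end{equation}
In case (I), the blow down about the origin has $\mu\ne0$, so $W$ is not constant. The left side is then at least $cr_0^{-\tau}$, and we reach the same contradiction.

In case (II) let $w=\vr^{-2-2q}$, so that $\cQ=\cQ'=\int_\Omega w$ and $|\nabla w|\le Cw/\lambda$. From $V\le C\lambda$ and
\[
\frac n\lambda\int_\Omega wV=\int_\Omega w|\nabla V|^2+\int_\Omega V\langle\nabla w,\nabla V\rangle
\]
we get $\int_\Omega wP\le C\int_\Omega w|\nabla V|^2$. Since $1\le2P+4f^2$, $w=o(R)$ and $\lambda^2w=o(1)$, \eqref{fL2} yields
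\[
\int_\Omega w\le o(1)\Big(\int_\Omega R|\nabla V|^2+\cE\Big).
\]
This contradicts \eqref{alex3}. $\square$

\section{Hypersurfaces meeting the compact part}

We now assume the hypotheses of Theorem \ref{halfspace}, so we are in case (III). We do not rescale. By Theorem \ref{bound}, $V_j$ converges locally uniformly to a Lipschitz function $W\ge0$ on $M$. It vanishes on $\Sigma_\infty$. Off $\Sigma_\infty$ it is harmonic and the convergence is smooth. So each component $U$ of $\{W>0\}$ is a component of $M\setminus\Sigma_\infty$.

We will construct a parallel spinor on $U$. The argument combines Witten's spinors \cite{Witten,PT} with a spinorial inequality of Heintze--Karcher type; for the use of spinors in such inequalities see Desmonts \cite{Desmonts}. Let $D$ be the Dirac operator, and let $\mathcal T$ be the twistor operator, so that $|\nabla\phi|^2=|\mathcal T\phi|^2+\frac1n|D\phi|^2$. Inner products are real. Note that $i\nu\cdot$ is a self-adjoint involution.

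Take $\rho_*$ so large that $\bar\cB\subset\{r<\rho_*\}$ and that, for every constant unit spinor $\psi_\infty$, there is $\psi_0$ on $\{r>\rho_*\}$ with $D\psi_0=0$ and $\psi_0-\psi_\infty=O_1(r^{-q})$. This is possible because, for the metric cut off at a large radius, $D:C^{1,\alpha}_{-q}\to C^{0,\alpha}_{-1-q}$ is a small perturbation of the Euclidean operator, which is invertible as $0<q<n-1$. Put $\psi=\zeta\psi_0$. Then $D\psi$ has compact support, $\nabla\psi\in L^2$, and $\Delta|\psi|^2\in L^1$ by the Lichnerowicz formula.

The domain $\Omega^+=\Omega\setminus\bar\cB$ is connected, since $\Sigma$ and $M\setminus\cB$ are. Fix a sign, and consider the MIT boundary conditions
\begin{equation}\label{MIT}
i\nu\cdot\phi=-\phi\ \text{ on }\Sigma,\qquad i\nu\cdot\phi=\pm\phi\ \text{ on }\partial\cB\cap\Omega .
\end{equation}
They are elliptic, the adjoint conditions have the opposite signs, and under either set of conditions
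\begin{equation}\label{spinreilly}
\int_{\Omega^+}|D\phi|^2=\int_{\Omega^+}\Big(|\nabla\phi|^2+\frac R4|\phi|^2\Big)+\frac H2\int_\Sigma|\phi|^2;
\end{equation}
see \cite{HMR}. Since $H>0$, the kernel and cokernel vanish. So there is a unique $\Phi=\Phi_j$ satisfying \eqref{MIT} and $D\Phi=\frac{in}\lambda\psi$. We compare it with
\[
\Psi=(\sqrt P+i\nabla V\cdot)\psi,\qquad\eta=\Phi-\Psi .
\]

\begin{lem}\label{spinor}
We have $\int_{\Omega^+}|\mathcal T\Phi|^2\to0$ and $\int_{\Omega^+}|\nabla\eta|^2\le C$. For $a\ge1$,
\begin{equation}\label{hardy}
\int_{\Omega^+}\frac{\zeta_0|\eta|^2}{r^2+a^2}\le C\Big(1+\frac\lambda a\Big).
\end{equation}
\end{lem}

\begin{proof}
On $\Sigma$ we have $\Psi=t(1-i\nu\cdot)\psi$, and $\Psi=0$ near $\cB$. So $\eta$ satisfies \eqref{MIT}. Since $|\nabla\sqrt P|\le|E|$, we have $D\Psi=\frac{in}\lambda\psi+O(|E|+|\nabla\psi|)$. Thus $D\eta$ is bounded in $L^2$, and \eqref{spinreilly} gives
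\[
\int_{\Omega^+}|\nabla\eta|^2+H\int_\Sigma|\eta|^2\le C.
\]
The field $Z=\zeta_0\nabla\log(r^2+a^2)$ satisfies $\dv Z\ge c\zeta_0/(r^2+a^2)$ when $\rho_*$ is large. Integrating $\dv(|\eta|^2Z)$ and using Cauchy--Schwarz gives \eqref{hardy}. With $a=1$ it implies $\int|\Phi||D\psi|\le C\sqrt\lambda$.

Let $J=\frac n\lambda\int_\Omega|\psi|^2$. By \eqref{spinreilly},
\[
\int_{\Omega^+}|\mathcal T\Phi|^2+\frac H2\int_\Sigma|\Phi|^2\le\frac{n-1}n\int_{\Omega^+}|D\Phi|^2=HJ .
\]
Green's formula for $D$ gives
\[
\int_\Sigma\langle\Phi,\psi\rangle=J-\int_{\Omega^+}\langle\Phi,iD\psi\rangle=J+O(\sqrt\lambda),\qquad\int_\Sigma\langle i\nu\cdot\psi,\psi\rangle=O(1).
\]
On $\Sigma$ we have
\[
0\le\tfrac12|\Phi-(1-i\nu\cdot)\psi|^2=\tfrac12|\Phi|^2-2\langle\Phi,\psi\rangle+|\psi|^2-\langle i\nu\cdot\psi,\psi\rangle .
\]
Combining these with \eqref{green}, we get
\[
\int_{\Omega^+}|\mathcal T\Phi|^2\le H\Big(\int_\Sigma|\psi|^2-J\Big)+o(1)=\frac1\lambda\cS(|\psi|^2\Id)+H\int_\Omega V\Delta|\psi|^2+o(1).
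\]
By Lemma \ref{slow} for $|\psi|^2\Id-\nabla X$, and Lemma \ref{identity}, the right side equals
\[
\int_\Omega\frac V\lambda\Big(\langle G,\nabla X\rangle+\frac12\dv(RX)+(n-1)\Delta|\psi|^2\Big)+o(1).
\]
The bracket is a fixed integrable function, since $\tr G=(1-\frac n2)R$. The factor $V/\lambda$ is bounded and tends to $0$ pointwise. So the integral tends to $0$.
\end{proof}

\begin{lem}\label{ricciflat}
Every component $U$ of $\{W>0\}$ is Ricci flat and disjoint from $\bar\cB$.
\end{lem}

\begin{proof}
By Lemma \ref{flow}, $|\nabla^2W|\le CW^{-n/2}$. So along the forward gradient line of $W$ from $x\in U$, the function $|\nabla W|^2$ varies by at most $C_1W(x)^{-\sigma}$, for a constant $C_1$. If $|\nabla W|^2\le2C_1W^{-\sigma}$ held on all of $U$, then $W1_U=O(r^{4/5})$, contrary to Lemma \ref{liouville}. Hence there are $p>0$ and a gradient line in $U$ along which $|\nabla W|^2\ge4p$ and $W\to\infty$. Choose points $y_k$ on it with $W(y_k)\to\infty$ and $\nabla W(y_k)\to e\ne0$ in the coordinates. Choose $\psi_\infty$ with $ie\cdot\psi_\infty=|e|\psi_\infty$. Below, constants may depend on $p$.

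Fix a large $k$. For large $j$, Lemma \ref{flow} shows that $P\ge2p$ along the gradient line $\gamma$ of $V_j$ from $y_k$. As long as $V\le p\lambda/2$ we therefore have $|\nabla V|^2\ge p$. So $\gamma$ reaches the level $p\lambda/2$, at a point where $r\le C\lambda$. Parametrize $\gamma$ by the value $v$ of $V$, so that $|\gamma'|\le C$. Let $u(v)$ be the Euclidean mean of $|\eta|$ over $B_{cv}(\gamma(v))\subset\Omega\cap\{\zeta=1\}$. By Lemma \ref{spinor}, $|u'(v)|\le Cv^{-n/2}$. By \eqref{hardy} with $a=\lambda$, $u(p\lambda/2)\le C\lambda^{-\sigma}$. Integrating, we find that the mean of $|\eta_j|$ over $B^k=B_{cW(y_k)}(y_k)$ is at most $CW(y_k)^{-\sigma}$ for large $j$, after decreasing $c$.

Let $U^+$ be the component of $U\setminus\bar\cB$ which contains $y_k$ for large $k$. By the Poincar\'e inequality, $\Phi_j$ is locally bounded in $H^1$ on $U^+$, up to the smooth part $\partial U^+\cap U\subset\partial\cB$ of its boundary. Since $\mathcal T\Phi_j\to0$ and $D\Phi_j\to0$, a subsequence converges to a parallel spinor $\Phi_\infty$. The oscillation of $\nabla W$ on $B^k$ tends to $0$. So the mean of $\big|\Phi_\infty-2|e|\psi_\infty\big|$ over $B^k$ tends to $0$, and $\Phi_\infty\ne0$.

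The two signs in \eqref{MIT} give two parallel spinors with the same asymptotic value, so they give the same spinor. On $\partial U^+\cap U$ it would satisfy both boundary conditions, and hence vanish. So this set is empty and $U^+=U$. A manifold with a nonzero parallel spinor is Ricci flat.
\end{proof}

\begin{lem}\label{flat}
Every component $U$ is isometric to $\R^{n-1}\times(0,\infty)$, and $W$ is $t_U$ times the last coordinate, with $0<t_U\le1$.
\end{lem}

\begin{proof}
We return to \eqref{basic}. By Lemma \ref{ricciflat}, $V|G|\to W|G|=0$ pointwise, and $V|G|\le Cr^{-1-q}\in L^2$. Hence $\int V\langle G,E\rangle\to0$. The remaining terms from \eqref{dxi} and \eqref{Rterm} which contain $V/\lambda$ tend to $0$ by dominated convergence. Finally $-\int_\Omega R|\nabla V|^2\le C\int_\cB|\nabla V|^2\to0$, because $W=0$ in $\cB$. Thus $\cE\to0$, and $\nabla^2W=0$ on $U$.

So $|\nabla W|$ is a constant $t_U>0$, and $t_U\le1$ by Lemma \ref{upper}. The gradient flow identifies $U$ with a Riemannian product $S\times(0,\infty)$, where the level set $S$ is connected and complete. The curvature is constant along each flow line and tends to $0$ at infinity, so $S$ is flat. If $S$ were not $\R^{n-1}$, then $M$ would contain geodesic loops of a fixed length arbitrarily far out, which is impossible.
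\end{proof}

\paragraph{Proof of Theorem \ref{halfspace}.}
Comparing volume growth shows that there are at most two components $U$. Following the vertical geodesics, each isometry in Lemma \ref{flat} extends to an isometric immersion of the closed half-space. It is proper, because bounded sets have finite volume.

Suppose two boundary points of these half-spaces have the same image. Their inner normals are then opposite, and the two totally geodesic sheets coincide near that image. The set of boundary points glued in this way is open and closed. So the union of the closed half-spaces involved is open and closed in $M$, and $M$ is flat, contrary to our assumption. Hence $\Pi=\partial\{W>0\}\subset\Sigma_\infty$ is a disjoint union of at most two properly embedded totally geodesic hyperplanes. So far it could be empty.

Let $\Gamma\subset\Sigma_\infty$ be the set of points in every neighborhood of which the areas of $\Sigma_j$ are unbounded. It is compact, by \eqref{tmass} and Theorem \ref{weighted}. We use two results of White \cite{White}. First, $\Gamma$ is a minimal set, and so is the support of a stationary varifold. Second, a minimal set which lies on one side of a connected smooth minimal hypersurface, and touches it, contains it. In particular $\Gamma\cap\Pi=\emptyset$.

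On $M\setminus\Gamma$ the $\Sigma_j$ converge to a stationary integral varifold. Its weight $\mu$ has support $\Sigma_\infty\setminus\Gamma$, so $\mu\ge[\Pi]$. By \eqref{green}, $t[\Sigma_j]\to\Delta W=\sum_Ut_U[\partial U]$. So Theorem \ref{weighted} gives
\[
\int_{\{r>2\rho_*\}}r^{-1-q}\,d\Big(\mu-\sum_Ut_U[\partial U]\Big)<\infty .
\]
Since $1+q<n-1$, this forces $t_U=1$. Then $\mu'=\mu-[\Pi]$ is the weight of a stationary integral varifold. By the monotonicity formula, $\mu'(B(y,c_0r(y)))\ge cr(y)^{n-1}$ at each far point $y$ of its support. So this support is bounded, and by White's results it is disjoint from $\Pi$.

Therefore $\Sigma_\infty$ is the disjoint union of $\Pi$ and the compact set $\Gamma\cup\operatorname{spt}\mu'$. Since $\Sigma_j$ is connected and $r_1\to\infty$, this compact set is empty. Hence $\Pi=\Sigma_\infty\ne\emptyset$, and by Allard's theorem $\Sigma_j\to\Pi$ locally smoothly with multiplicity one. As $\Omega_j$ eventually contains each compact subset of $\{W>0\}$, it converges to this set.

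Conversely, a half-space contains round spheres of arbitrarily large radius through a fixed point. $\square$

\paragraph{Proof of Corollary \ref{foliation}.}
For large $s$, the unbounded component of $M\setminus\Sigma_s$ is $F((s,\infty)\times S)$. So the enclosed domains $\Omega_s$ increase and exhaust $M$, and $r_0(s)$ is continuous and tends to infinity. Suppose $\Sigma_{s_j}$ is not a canonical leaf for some $s_j\to\infty$, and put $\rho=r_0(s_j)$. By the proof of Theorem \ref{main} and connectedness, the blow down contains a second unit ball touching $B_1$. So $\Omega_{s_j}\supset B_{0.9\rho}(p)$ for some $p$ with $|p|=2\rho$. Choose $s_j'>s_j$ with $r_0(s_j')=2\rho$. By Theorem \ref{main}, $\Sigma_{s_j'}$ passes within $o(\rho)$ of every point of $\partial B_{2\rho}$, and in particular of $p$. This contradicts $\Omega_{s_j}\subset\Omega_{s_j'}$. $\square$

\paragraph{Proof of Corollary \ref{criteria}.}
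The first two conditions give $N=1$ directly. For the others, suppose $N\ge2$ along a sequence with $r_0\to\infty$. The blow down about the origin is a locally finite union of unit balls. It includes $B_1$ and a ball $U$ touching $B_1$ at a point $z$.

A generic ray from $0$ through $U$ leaves $B_1$ at a point where no other ball touches, so $\Omega$ is not star-shaped. For almost every small $s$, adding $B_s(z)$ to $\hat\Omega_j$ removes, in the limit, area at least $cs^{n-1}$ and adds area $O(s^n)$. So $\Sigma$ is not outer-minimizing.

Finally, points have zero capacity in $S^{n-1}$. So each of $\partial B_1$ and $\partial U$ carries a function $u$ which vanishes near the contact points and satisfies $\int|\nabla u|^2<(n-1)\int u^2$. By the $C^2$ convergence, the second variation of $\Sigma$ is negative on a two-dimensional space. This space contains a nonzero function of mean zero, so $\Sigma$ is not stable. $\square$

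\paragraph{Proof of Corollary \ref{global}.}
The positive mass theorem for spin manifolds with minimal boundary \cite{Witten,Bartnik,BC} gives $m>0$. Consider CMC boundaries disjoint from $\bar\cB$ with $H\to0$ and $r_1\to\infty$. The point $p$ is not in the closure of any flat open subset of $M\setminus\bar\cB$. So if they enclose $p$, Theorem \ref{halfspace} gives $r_0\to\infty$. They then enclose every compact set eventually, and Theorem \ref{main} and Corollary \ref{criteria} apply. Under \eqref{Rcond}, $M$ contains no Euclidean half-space. So $r_0\to\infty$ whether or not they enclose $p$, and Theorem \ref{alexandrov} applies. $\square$

\end{document}
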